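\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theor}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corol}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{ques}{Question}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\BB}{{\mathbf B}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\Ga}{\Gamma}
\newcommand{\lo}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}

\title{On fibrations of complex hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\baselineskip 14pt
\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction and results}

\subsection{The main result}
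This paper is concerned with the problem of deciding which closed
locally symmetric manifolds of non-compact type are fibre bundles. For
irreducible manifolds of rank at least two, Margulis's normal subgroup
theorem \cite{mar} leaves no room for a fibration. In rank one, lattices
have many normal subgroups and fibrations do occur: every closed
hyperbolic $3$-manifold has a finite cover which fibres over the circle
\cite{agol}. We study the closed {\em complex hyperbolic} manifolds,
that is, the quotients $\Ga\backslash\BB^n$ of the unit ball of $\CC^n$ by
torsion-free cocompact lattices $\Ga\subset PU(n,1)$.

\begin{ques}\label{question}
Can a closed complex hyperbolic manifold be a fibre bundle whose base
and fibre are closed manifolds of positive dimension?
\end{ques}

For $n=2$ the answer has been known to be negative since the work of
Kapovich \cite{kap}, Hillman \cite{hil} and Kotschick \cite{kot},
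combined with a theorem of Liu \cite{liu}. For $n\geq3$, Koziarz and Mok
\cite{km} excluded {\em holomorphic} submersions onto bases of {\em
constant holomorphic sectional curvature}. They point out, after their
Corollary~2, that other bases remain open even in the holomorphic
category.

We answer question~\ref{question} in all dimensions and for arbitrary
topological bundles. The obstruction lies in the fundamental group.

\begin{theor}\label{main}
Let $\Ga\subset PU(n,1)$ be a torsion-free cocompact lattice and let
\begin{equation}\label{ext}
1\lo N\lo\Ga\lo Q\lo1
\end{equation}
be an exact sequence in which $N$ and $Q$ are of type $F$. Then $N$ or
$Q$ is trivial.
\end{theor}

\begin{rem}
A group is of type $F$ when it has a finite classifying complex. Such a
group is torsion-free, and its finite index subgroups are of type $F$.
\end{rem}

The following points help to situate theorem~\ref{main}.
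\begin{itemize}
\item The lattice is not assumed to be arithmetic, and $Q$ is not
assumed to be linear, residually finite or K\"ahler.
\item The arguments in dimension two begin by converting a surjection
onto a surface group into a holomorphic map to a curve \cite{abr}. For a
general $Q$ there is no space to which one could map holomorphically, or
even harmonically. Most of the paper is devoted to producing such a
space.
\item A strong finiteness assumption on $N$ is necessary. Some lattices
of Livn\'e surject onto surface groups with finitely generated kernel
(see \cite{kap}). For every $n$, Llosa Isenrich and Py \cite{lp}
constructed sequences (\ref{ext}) with $Q=\ZZ$ and $N$ of type
$F_{n-1}$.
\end{itemize}

\subsection{Application to fibre bundles}
Say that a closed manifold {\em fibres} if it is the total space of a
locally trivial bundle whose base and fibre are closed topological
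manifolds of positive dimension.

\begin{corol}\label{bundle}
A closed manifold which is homotopy equivalent to a closed complex
hyperbolic manifold does not fibre.
\end{corol}

Balls are the only bounded symmetric domains to which Margulis's theorem
does not apply. The Hermitian case of the problem is therefore settled.

\begin{corol}\label{hermitian}
Let $\Omega$ be a bounded symmetric domain and $\Ga$ an irreducible
torsion-free cocompact lattice in the identity component of its
automorphism group. Then $\Ga\backslash\Omega$ does not fibre.
\end{corol}

\subsection{Ingredients for the proof}
The plan resembles that of Klingler's paper \cite{kling} on the cohomology of
K\"ahler groups. There, a representation which cannot be deformed is
promoted by non-Abelian Hodge theory to a polarized complex variation of
Hodge structure ($\CC$VHS). Its period map is then studied through a
first Pontryagin form which has a sign, so that a vanishing in cohomology
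becomes a pointwise constraint. We take two analogous steps, the second
suggested by that paper, for other
representations and another Pontryagin class. No statement of
\cite{kling} is used in the proofs.

We argue by contradiction. Suppose that $N$ and $Q$ in (\ref{ext}) are
both non-trivial, and let $X=\Ga\backslash\BB^n$. After passing to a
finite index subgroup (section~\ref{normal}) we are in the following
situation:
\begin{itemize}
\item[$(*)$] $\Ga\subset SU(n,1)$ is a torsion-free cocompact lattice, and
$N$, $Q$ are orientable Poincar\'e duality groups of type $F$, of
dimensions $2d\geq2$ and $2b\geq2$, with $d+b=n$.
\end{itemize}

Although nothing is assumed about the linear representations of $Q$, the
extension provides some: $Q$ acts on $H^\bullet(N,V)$ for every
representation $V$ of $\Ga$. We take for $V$ a {\em regular} local
system, meaning a Galois conjugate of an irreducible representation
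$V_\lambda$ of $SU(n,1)$ with strictly dominant highest weight $\lambda$.

\begin{theor}\label{vhs}
Assume $(*)$ and let $V$ be a regular local system.
\begin{itemize}
\item[(a)] $H^j(N,V)=0$ for $j\neq d$.
\item[(b)] The representation $W(V):=H^d(N,V)$ of $Q$, seen as a local
system on $X$, underlies a $\CC$VHS.
\item[(c)] Every $q\neq1$ in $Q$ acts with infinite order on
$W(V_\lambda)$ for some strictly dominant $\lambda$.
\end{itemize}
\end{theor}

Thus a purely topological Gauss--Manin system carries a Hodge structure.
The rigidity behind (b) is obtained by recognizing the representations of
$Q$, among those of $\Ga$, from the growth of their cohomology in finite
covers. This growth is invariant under Simpson's $\CC^*$-action.

The period map of sufficiently many $W(V)$ then turns the extension into
a holomorphic fibration.

\begin{theor}\label{subm}
Assume $(*)$. There is a holomorphic submersion with connected fibres
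from $X$ onto a smooth projective variety $Z$ of dimension $b$.
\end{theor}

The main point here is the inequality $\dim Z\leq b$. We obtain it by
comparing the growth of Hodge numbers on $X$ and on a $b$-dimensional
linear section. The smoothness of the map comes from the decomposition
theorem and Poincar\'e duality for $Q$.

The last step is short. Integration along the fibres shows that $K_Z$ is
ample and that
$$c_1(Z)^2-(b+1)\,p_1(Z)=0\quad\text{in } H^4(Z,\RR).$$
The Chern--Weil integrand of this class for the K\"ahler--Einstein metric
has a sign \cite{yau}. Its vanishing makes $Z$ a ball quotient, which is
the case excluded by Koziarz and Mok.

\subsection{Organization of the paper}
Section~\ref{nonab} lists the facts from Hodge theory which we need.
Section~\ref{ball} contains the reduction to $(*)$ and the properties of
regular local systems. Theorem~\ref{vhs} is proved in
section~\ref{kernel} and theorem~\ref{subm} in section~\ref{period}.
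In section~\ref{first} we compute the first Pontryagin class of $Z$, and
in section~\ref{end} we deduce theorem~\ref{main} and its corollaries.

\section{Non-Abelian Hodge theory}\label{nonab}

In this section $X$ is any connected smooth projective variety, of
dimension $n$. Throughout the paper representations and local systems
have finite rank, and are complex unless otherwise stated. We write $h^i$
for $\dim H^i$.

\subsection{The $\CC^*$-action}
A semisimple local system $U$ on $X$ corresponds to a polystable Higgs
bundle $(E,\theta)$ with vanishing Chern classes. For $t\in\CC^*$, let
$U_t$ be the semisimple local system corresponding to $(E,t\theta)$.

\begin{theor}[Simpson {\cite[\S1, \S2, \S4]{si}}]\label{simpson}
The action $U\mapsto U_t$ preserves rank and irreducibility, and commutes
with duals, tensor products and pull-backs. Moreover:
\begin{itemize}
\item[(a)] $h^i(X,U_t)=h^i(X,U)$ for all $i$ and $t$.
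\item[(b)] If $U$ underlies a $\CC$VHS then $U_t\simeq U$ for all $t$.
Conversely, if $U_t\simeq U$ for one $t$ which is not a root of unity,
then $U$ underlies a $\CC$VHS.
\item[(c)] An irreducible local system with trivial determinant which is
rigid as an $SL$-local system underlies a $\CC$VHS.
\end{itemize}
\end{theor}

Part (a) holds because the cohomology of $U$ is that of the Dolbeault
complex of $(E,\theta)$, and rescaling $\theta$ gives an isomorphic
complex.

\subsection{Cohomology of a $\CC$VHS}
Let $A$ be a $\CC$VHS. We denote by $A^p=F^p/F^{p+1}$ its Hodge bundles,
and by $A^{\rm top}$ the non-zero one of largest index.

\begin{theor}[Deligne, see {\cite[\S2]{zu}}]\label{deligne}
There is a grading $H^k(X,A)=\bigoplus_rH^k(X,A)^r$, compatible with
pull-backs, morphisms of variations and cup products, such that
$$H^k(X,A)^r\simeq\mathbb H^k\bigl(X,\;A^r\to
A^{r-1}\otimes\Omega^1_X\to\cdots\to A^{r-n}\otimes\Omega^n_X\bigr).$$
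On the primitive part of $H^n(X,A)$, the Hermitian intersection form
defined by the polarization makes the grading orthogonal and is definite
on each piece.
\end{theor}

\subsection{Hodge modules}
The following results of Saito \cite{sa1,sa2} are used only in
section~\ref{direct}.

\begin{theor}[Saito]\label{saito}
Let $Z$ be a smooth projective variety.
\begin{itemize}
\item[(a)] For a morphism $f:X\to Z$, the complex $Rf_*\QQ$ is a finite
direct sum of shifts of perverse sheaves, each of which underlies an
irreducible polarizable Hodge module. Each of them is the intersection
complex of an irreducible polarizable rational variation of Hodge
structure on a smooth locally closed subvariety.
\item[(b)] Let $P\neq0$ be a perverse sheaf underlying a rational or real
polarizable Hodge module. Let $\mathcal S(P)$ be the first non-zero step
of the Hodge filtration of the associated right $\mathcal D$-module. It is
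a coherent $\mathcal O_Z$-module, and $H^0(Z,\mathcal S(P))$ injects into
$H^0(Z,P)\otimes\CC$.
\item[(c)] If $A$ is a real polarized variation of Hodge structure on
$Z$, then $P\otimes A$ underlies a real polarizable Hodge module, and
$\mathcal S(P\otimes A)=\mathcal S(P)\otimes A^{\rm top}$.
\end{itemize}
\end{theor}

\section{Local systems on ball quotients}\label{ball}

\subsection{Reduction to $(*)$}\label{normal}
Consider a sequence (\ref{ext}) with $N$ and $Q$ non-trivial and of type
$F$. As $\Ga$ is a Poincar\'e duality group of dimension $2n$, the groups
$N$ and $Q$ are Poincar\'e duality groups, of positive dimensions adding
up to $2n$ \cite{got}. We have $\chi(N)\chi(Q)=\chi(\Ga)\neq0$, so both
dimensions are even. In particular $n\geq2$.

A finite index subgroup of $\Ga$ inherits an extension of the same kind.
By Selberg's lemma the preimage of $\Ga$ in $SU(n,1)$ has a torsion-free
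subgroup of finite index, and this subgroup injects into $PU(n,1)$.
Passing to a further subgroup we make $Q$ orientable. Then $N$ is
orientable, and $Q$ acts trivially on $H^{2d}(N,\ZZ)\simeq\ZZ$, because
$H^{2b}(Q,H^{2d}(N,\ZZ))=H^{2n}(\Ga,\ZZ)\simeq\ZZ$.

{\em From here to the end of section~\ref{period} we assume $(*)$.} We
identify representations of $\Ga$ with local systems on
$X=\Ga\backslash\BB^n$, and representations of $Q$ with representations
of $\Ga$ which are trivial on $N$.

\subsection{Regular local systems}
The standard representation $\CC^{n+1}$ of $\Ga$ is irreducible. It
underlies a $\CC$VHS with two Hodge bundles, the top one being the
tautological line bundle $L$. One has $L^{n+1}\simeq K_X$, so $L$ is
ample. We put $\ell=c_1(L)$.

Since $n\geq2$, Weil's theorem \cite{weil} gives
$H^1(\Ga,\mathfrak{sl}_{n+1}(\CC))=0$. By Esnault and Groechenig
\cite{eg}, an irreducible cohomologically rigid local system with finite
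determinant on a smooth projective variety is integral. Hence $\Ga$ is
conjugate into $SL_{n+1}(\mathcal O)$, where $\mathcal O$ is the ring of
integers of a number field $\mathbb K\subset\CC$.

Let $V_\lambda$ be the irreducible representation of $SL_{n+1}(\CC)$ with
highest weight $\lambda$. It has a $\Ga$-invariant $\mathcal O$-form
$M_\lambda$, and
$$M_\lambda\otimes_\ZZ\CC=\bigoplus_{\sigma:\mathbb K\to\CC}V_\lambda^\sigma .$$

\begin{defi}
A local system on $X$ is regular if it is one of the $V_\lambda^\sigma$
with $\lambda$ strictly dominant.
\end{defi}

We denote by $\varpi$ the highest weight of $\CC^{n+1}$.

\begin{prop}\label{regular}
Let $V$ be a regular local system.
\begin{itemize}
\item[(a)] $H^k(\Ga',V)=0$ for every $k\neq n$ and every finite index
subgroup $\Ga'\subset\Ga$.
\item[(b)] $V$ underlies a $\CC$VHS.
\end{itemize}
Moreover one can choose $V$ so that $H^0(X,K_X\otimes V^{\rm top})\neq0$.
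\end{prop}

\begin{proof}
For $V=V_\lambda$, (a) is the classical vanishing theorem for regular
coefficients. It follows from Matsushima's formula \cite{bw} and
\cite{vz}: the only unitary representations which have cohomology with
such coefficients are discrete series, and they contribute only in degree
$n$. Galois conjugation does not change the dimension of group
cohomology, which gives (a) in general.

The $\sigma$-conjugate of $\CC^{n+1}$ is again irreducible and
cohomologically rigid, so it underlies a $\CC$VHS by
theorem~\ref{simpson}(c). Applying a Schur functor gives (b).

Finally, $V_\lambda^{\rm top}$ is the homogeneous bundle defined by the
irreducible representation with highest weight $\lambda$ of the Levi
factor of the stabilizer of a line. Hence
$V_{\lambda+m\varpi}^{\rm top}=V_\lambda^{\rm top}\otimes L^m$. As $L$ is
ample, $V_{\lambda+m\varpi}$ has the last property for large $m$.
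\end{proof}

\section{Cohomology of the normal subgroup: proof of theorem~\ref{vhs}}
\label{kernel}

\subsection{Growth in finite covers}
Choose a decreasing sequence of finite index normal subgroups
$Q_m\subset Q$ such that every finite index subgroup contains one of them.
Put $e_m=[Q:Q_m]$. We do not assume that $e_m$ tends to infinity. Let
$\Ga_m\subset\Ga$ be the preimage of $Q_m$ and
$X_m=\Ga_m\backslash\BB^n$. After extracting a subsequence the limits
$$\beta_i=\lim_m h^i(Q_m,\CC)/e_m$$
exist. They satisfy $\beta_i=\beta_{2b-i}$ and
$\sum(-1)^i\beta_i=\chi(Q)\neq0$.

The next lemma is an elementary case of the twisting principle of
Boschheidgen and Jaikin-Zapirain \cite{bj}. The proof by reduction modulo
$p$ is theirs.

\begin{lemma}\label{twist}
For every representation $U$ of $Q$ one has
$$\limsup_m h^i(Q_m,U)/e_m\leq\beta_i\dim U .$$
If $U$ has a $Q$-invariant $\ZZ$-form, then $h^i(Q_m,U)/e_m$ converges to
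$\beta_i\dim U$.
\end{lemma}

\begin{proof}
Suppose first that $U$ has an invariant $\ZZ$-form $U_\ZZ$. Fix a finite
free resolution $C_\bullet$ of $\ZZ$ over $\ZZ Q$. The complex
$\Hom_Q(C_\bullet,\ZZ[Q/Q_m]\otimes U_\ZZ)$ computes
$H^\bullet(Q_m,U_\ZZ)$. Its differentials are integer matrices of size
$O(e_m)$ whose columns have norm bounded independently of $m$.

If such a matrix has rank $r$, and rank $r_p$ modulo a prime $p$, then its
minors of size $r$ are divisible by $p^{r-r_p}$. Hadamard's inequality,
applied to a non-zero minor, gives $(r-r_p)\log p=O(e_m)$. Hence
\begin{equation}\label{modp}
0\leq h^i(Q_m,U_\ZZ/p)-h^i(Q_m,U)\leq c_U\,e_m/\log p,
\end{equation}
where $c_U$ depends neither on $m$ nor on $p$. For fixed $p$ and large
$m$, the group $Q_m$ acts trivially on $U_\ZZ/p$, so
$h^i(Q_m,U_\ZZ/p)=\dim U\cdot h^i(Q_m,\mathbb F_p)$. Apply (\ref{modp}) to
$U$ and to the trivial representation, then let $m$ and afterwards $p$
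tend to infinity. This proves the second assertion.

A general $U$ is defined over a finitely generated subring of $\CC$. This
ring has a finite residue field of characteristic $p$ for every large
$p$. Ranks of matrices can only drop under reduction, so
$h^i(Q_m,U)\leq\dim U\cdot h^i(Q_m,\mathbb F_p)$ for large $m$. We conclude
by (\ref{modp}) for the trivial representation.
\end{proof}

\subsection{Proof of theorem~\ref{vhs}(a)}
Let $\lambda$ be strictly dominant and $M=M_\lambda\otimes_\ZZ\CC$. The
representations $H^j(N,M)$ of $Q$ have invariant $\ZZ$-forms. They are not
all zero, since $\chi(N)\neq0$. Let $j_0\leq j_1$ be the extreme degrees
in which they are non-zero, and let $i_0\leq i_1$ be the extreme indices
with $\beta_i\neq0$. Consider the Hochschild--Serre spectral sequence
$$E_2^{i,j}=H^i(Q_m,H^j(N,M))\Longrightarrow H^{i+j}(\Ga_m,M).$$

By lemma~\ref{twist}, the dimensions of $E_2^{i_0,j_0}$ and
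$E_2^{i_1,j_1}$ are asymptotic to positive multiples of $e_m$. Every
differential entering or leaving one of these two positions has its other
end of dimension $o(e_m)$. Both positions therefore contribute to the
abutment for large $m$. Proposition~\ref{regular}(a) gives
$i_0+j_0=i_1+j_1=n$. So $i_0=i_1$, and this common value is $b$ by the
symmetry of the $\beta_i$. Then $j_0=j_1=d$, which proves (a). \qed

\medskip
We record some consequences. We have just seen that $\beta_i=0$ for
$i\neq b$, so that $\beta:=\beta_b=|\chi(Q)|$ is positive. By
lemma~\ref{twist} and a count of Euler characteristics, every
representation $U$ of $Q$ satisfies
\begin{equation}\label{growthQ}
h^b(Q_m,U)=\beta e_m\dim U+o(e_m),\qquad
h^i(Q_m,U)=o(e_m)\quad(i\neq b).
\end{equation}
Now let $U$ be any representation of $\Ga$. In its Hochschild--Serre
spectral sequence, all columns $i\neq b$ have dimension $o(e_m)$. So the
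inflation map $H^b(Q_m,U^N)\to H^b(X_m,U)$ has kernel and cokernel of
dimension $o(e_m)$, and
\begin{equation}\label{growthX}
h^b(X_m,U)=\beta e_m\dim U^N+o(e_m).
\end{equation}

Let $V$ be regular and $W=W(V)$, so that $\dim W=|\chi(N)|\dim V$. For a
representation $A$ of $Q$, the spectral sequence of $V\otimes A$ has a
single row, whence
\begin{equation}\label{row}
H^{i+d}(X,V\otimes A)=H^i(Q,W\otimes A).
\end{equation}
The same holds for $X_m$ and $Q_m$. In particular, for a representation
$U$ of $Q$,
\begin{equation}\label{hom}
H^d(X,U^*\otimes V)=\Hom_Q(U,W).
\end{equation}
The spectral sequence is multiplicative. So if $c$ is an element of
(\ref{hom}), the map $H^i(Q,U\otimes A)\to H^i(Q,W\otimes A)$ induced by
$c$ becomes under (\ref{row}), up to sign, inflation followed by cup
product with $c$.

\subsection{Proof of theorem~\ref{vhs}(b)}

\begin{lemma}\label{sub}
Every irreducible subrepresentation $U$ of $W$ underlies a $\CC$VHS on
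$X$.
\end{lemma}

\begin{proof}
By theorem~\ref{simpson} we have $h^b(X_m,U_t)=h^b(X_m,U)$ for all $m$ and
$t$. Equation (\ref{growthX}) then gives $\dim(U_t)^N=\dim U$. In other
words, $U_t$ is again a representation of $Q$.

Since $V_t\simeq V$, theorem~\ref{simpson} and (\ref{hom}) give
$$\dim\Hom_Q(U_t,W)=h^d(X,(U^*\otimes V)_t)=\dim\Hom_Q(U,W)>0 .$$
Thus each $U_t$ is isomorphic to one of the finitely many irreducible
constituents of $W$. So $U_t\simeq U_{t'}$ for two distinct positive real
numbers $t,t'$, and theorem~\ref{simpson}(b) applies.
\end{proof}

It remains to prove that $W$ is semisimple. Let $S\subset W$ be the sum of
its irreducible subrepresentations. For each isomorphism class $U$
occurring in $S$, fix a $\CC$VHS on $U$ and a basis of (\ref{hom}) which
is homogeneous for the grading of theorem~\ref{deligne}. This gives a
decomposition
\begin{equation}\label{socle}
S=\bigoplus_aU_a ,
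\end{equation}
in which each $U_a$ is a $\CC$VHS and the inclusion $U_a\to W$ is a
homogeneous class $c_a\in H^d(X,U_a^*\otimes V)^{r_a}$.

Consider the graded subspace
$$I_m=\sum_ac_a\cup H^b(X_m,U_a)\subset H^n(X_m,V).$$
All of $H^n(X_m,V)$ is primitive, because $H^{n+2}(X_m,V)=0$. By
theorem~\ref{deligne} the intersection form is therefore non-degenerate
on $I_m$. Let $J_m$ be the image of $H^b(Q_m,S)$ in
$H^b(Q_m,W)=H^n(X_m,V)$. It is obtained by using only inflated classes in
the definition of $I_m$, so it has codimension $o(e_m)$ in $I_m$. Hence
\begin{equation}\label{small}
\dim(I_m\cap J_m^\perp)=o(e_m).
\end{equation}

On the other hand, Poincar\'e duality for $N$ and the polarization of $V$
define a non-degenerate $Q$-invariant form on $W$, which is Hermitian or
skew-Hermitian. By multiplicativity, the form it induces on $H^b(Q_m,W)$
is the intersection form of $H^n(X_m,V)$, up to a non-zero scalar. Put
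$S_0=S\cap S^\perp$. The image of $H^b(Q_m,S_0)$ in $H^b(Q_m,W)$ lies in
$J_m\cap J_m^\perp$. The kernel of this map is a quotient of
$H^{b-1}(Q_m,W/S_0)$, so by (\ref{growthQ}) the image has dimension
$\beta e_m\dim S_0+o(e_m)$. Comparing with (\ref{small}) gives $S_0=0$.

The subrepresentation $S^\perp$ thus contains no irreducible
subrepresentation. So it is zero, and $W=S$. \qed

\subsection{Proof of theorem~\ref{vhs}(c)}
Suppose that $q\neq1$ acts with finite order on $W(V_\lambda)$ for every
strictly dominant $\lambda$. Since $Q$ is torsion-free, we may replace $q$
by a power and assume that it acts trivially on one of these spaces, say
$W(V_{\lambda_0})$.

We compute Lefschetz numbers by means of the Reidemeister trace. Let
$g\in\Ga$ lift $q$, and let $C_\bullet$ be a finite free resolution of
$\ZZ$ over $\ZZ N$. Choose an augmentation-preserving chain map
$\psi:C_\bullet\to C_\bullet$ with $\psi(xc)=g^{-1}xg\,\psi(c)$ for
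$x\in N$. For every representation $V$ of $\Ga$, the action of $q$ on
$H^\bullet(N,V)$ is induced by the endomorphism
$\varphi\mapsto g\circ\varphi\circ\psi$ of $\Hom_N(C_\bullet,V)$. The
diagonal entries of $\psi$ in a $\ZZ N$-basis therefore provide finitely
many integers $n_k$ and elements $\gamma_k\in gN$, independent of $V$,
such that
\begin{equation}\label{lefschetz}
\sum_j(-1)^j\Tr(q\,|\,H^j(N,V))=\sum_kn_k\Tr(\gamma_k\,|\,V).
\end{equation}
Each $\gamma_k$ is a non-trivial element of a torsion-free cocompact
lattice, so it is loxodromic. It is thus diagonalizable, with an
eigenvalue of modulus $>1$.

Let $T\subset SL_{n+1}(\CC)$ be the diagonal torus and $\rho$ the half-sum
of the positive roots. For an arbitrary weight $\mu$ put
$D_\mu=\sum_w{\rm sgn}(w)\,w\mu$, the sum being over the Weyl group. The
quotient $D_\mu/D_\rho$ is a regular Weyl-invariant function on $T$. For
$\mu=\lambda+\rho$ with $\lambda$ dominant, it is the character of
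$V_\lambda$. Let $t_k\in T$ be conjugate to $\gamma_k$ and put
$$\Phi(\mu)=\sum_kn_k\,(D_\mu/D_\rho)(t_k).$$
To evaluate $D_\mu/D_\rho$ at $t_k$, apply to the identity
$D_\mu=(D_\mu/D_\rho)D_\rho$ an invariant differential operator $\partial$
on $T$, of minimal order such that $\partial D_\rho(t_k)\neq0$. We find
that $\Phi$ is an exponential polynomial on the weight lattice:
$$\Phi(\mu)=\sum_{t}P_t(\mu)\,\mu(t).$$
Here the $P_t$ are polynomials and $t$ runs over the distinct Weyl
conjugates of the $t_k$.

By (\ref{lefschetz}) and part (a), for strictly dominant $\lambda$ we have
$\Phi(\lambda+\rho)=(-1)^d\Tr(q\,|\,W(V_\lambda))$. Hence
$\Phi(\lambda_0+\rho)\neq0$ and
\begin{equation}\label{poly}
|\Phi(\lambda+\rho)|\leq|\chi(N)|\dim V_\lambda .
\end{equation}
The expansion of an exponential polynomial is unique, and $\Phi$ is
anti-invariant under the Weyl group. So the non-empty set of $t$ with
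$P_t\neq0$ is Weyl-invariant, and it contains an element $t$ with
$|\varpi(t)|>1$.

Applying difference operators, one writes the function $\mu\mapsto\mu(t)$
as a finite linear combination of translates of $\Phi$. Take $\mu_0$
sufficiently far from the walls of the dominant chamber. By (\ref{poly})
and Weyl's dimension formula, $|\mu_0(t)|\,|\varpi(t)|^m$ is then bounded
by a polynomial in $m\geq0$. This is absurd. \qed

\section{The period map: proof of theorem~\ref{subm}}\label{period}

\subsection{Construction of $f$}\label{construction}
Fix a $\CC$VHS on each $W(V)$. For a finite non-empty set $\Lambda$ of
strictly dominant weights, put
$$W_\Lambda=\bigoplus_{\lambda\in\Lambda}H^d(N,M_\lambda\otimes_\ZZ\CC)
=\bigoplus_{\lambda\in\Lambda}\bigoplus_\sigma W(V_\lambda^\sigma).$$
This is a $\CC$VHS whose monodromy group $\Delta$ preserves a $\ZZ$-form.
So $\Delta$ is discrete, and it acts properly discontinuously on the
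period domain $D$ of $W_\Lambda$. Let $f_\Lambda:X\to Z_\Lambda$ be the
Stein factorization of the period map $X\to\Delta\backslash D$. The space
$Z_\Lambda$ is compact and normal. The fibres of $f_\Lambda$ are the
maximal connected analytic subsets along which the Hodge filtration of
$W_\Lambda$ is locally constant.

The closed algebraic subsets $X\times_{Z_\Lambda}X$ of $X\times X$
decrease as $\Lambda$ increases. We fix $\Lambda$ for which this subset is
minimal, and we write $f:X\to Z$ for $f_\Lambda$ and $X_z$ for the reduced
fibre over $z$.

Along $X_z$, the monodromy of every $W_{\{\lambda\}}$ preserves the Hodge
metric and a $\ZZ$-form, so it is finite. By theorem~\ref{vhs}(c), {\em the
map $\pi_1(X_z)\to Q$ is trivial}. The $Q$-covering
$$\hat X=N\backslash\BB^n\lo X$$
is therefore trivial over $f^{-1}(O)$, for some neighbourhood $O$ of each
point of $Z$. As the fibres of $f$ are connected, the transition functions
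descend, and $\hat X$ is the pull-back of a $Q$-covering $\hat Z\to Z$. In
particular every representation of $Q$ defines a local system on $Z$.

An irreducible component $C$ of a fibre lifts to $\hat X$, which is a
$K(N,1)$. Since $\ell^{\dim C}\cdot C>0$, the group
$H^{2\dim C}(N,\RR)$ is non-zero. Hence
\begin{equation}\label{fibres}
\dim X_z\leq d\quad\text{for all }z,\qquad\text{and}\qquad\dim Z\geq b .
\end{equation}

The period map $\hat X\to D$ descends to a holomorphic map $\hat Z\to D$
with discrete fibres. So the Hodge filtration $F^\bullet$ of $W_\Lambda$
descends to $Z$. Let $\LL=\bigotimes_p\det F^p$ be Griffiths's line bundle
on $Z$, the product being over the $p$ with $0\neq F^p\neq W_\Lambda$. Its
curvature is semi-positive, and it is positive on tangent vectors not
killed by the period map \cite{gr}. Thus $\LL^{\dim Z'}\cdot Z'>0$ for
every subvariety $Z'\subset Z$. Being an image of $X$, the space $Z$ is
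Moishezon. By the Nakai--Moishezon criterion, $Z$ is projective and $\LL$
is ample.

Finally we put
$$A=\bigotimes_p\textstyle\bigwedge^{\rk F^p}W_\Lambda .$$
This is a $\CC$VHS whose monodromy factors through $Q$, and
$A^{\rm top}=f^*\LL$. We shift its indices so that $A^{\rm top}=A^0$.

\subsection{The dimension of $Z$}

\begin{prop}\label{dimension}
One has $\dim Z=b$, and every fibre of $f$ has pure dimension $d$.
\end{prop}

\begin{proof}
By proposition~\ref{regular} there is a regular $V$ such that
$K_X\otimes V^{\rm top}$ has a non-zero section. Index it so that
$V^{\rm top}=V^0$. We estimate in two ways the number
$$\nu(k)=\dim H^n(X,V\otimes S^kA)^n .$$
The variation $V\otimes S^kA$ has no Hodge bundle of positive index, so
the complex of theorem~\ref{deligne} has a single term. Therefore
\begin{equation}\label{lower}
\nu(k)=h^0(X,K_X\otimes V^0\otimes f^*\LL^k)\geq h^0(Z,\LL^k),
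\end{equation}
and the right-hand side grows like $k^{\dim Z}$.

Write $W(V)=\bigoplus_aU_a$ as in (\ref{socle}). By (\ref{row}), cup
product with the classes $c_a$ gives a surjection
$$\bigoplus_aH^b(X,U_a\otimes S^kA)\lo H^n(X,V\otimes S^kA).$$
Let $Y\subset X$ be a smooth complete intersection of very ample divisors,
of dimension $b$. By Lefschetz's theorem, restriction to $Y$ is injective
on $H^b$ with any local coefficients. Cup products and restriction respect
the gradings, so
\begin{equation}\label{upper}
\nu(k)\leq\sum_a\dim H^b(Y,U_a\otimes S^kA)^{n-r_a}.
\end{equation}

The groups on the right are computed by complexes whose terms are direct
sums of the bundles
$$\bigl(U_a^p\otimes(S^kA)^{-j}\bigr)_{|Y}\otimes\Omega^i_Y,\qquad
p-j+i=n-r_a,\quad j\geq0 .$$
The indices $(a,p,i,j)$ range over a finite set which does not depend on
$k$. A monomial of total index $-j$ has at most $j$ factors of negative
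index, and $A^0$ has rank one. So for $k\geq j$
$$(S^kA)^{-j}\simeq(S^jA)^{-j}\otimes f^*\LL^{k-j}.$$
Thus only finitely many fixed bundles on $Y$ occur, each twisted by
$f^*\LL^k$. All their cohomology groups have dimension $O(k^b)$, because
$\dim Y=b$. Hence $\nu(k)=O(k^b)$ by (\ref{upper}), and (\ref{lower})
gives $\dim Z\leq b$. Both assertions now follow from (\ref{fibres}).
\end{proof}

\subsection{Smoothness of $Z$}

\begin{prop}\label{smooth}
The variety $Z$ is smooth.
\end{prop}

\begin{proof}
Let $u\in H^{2b}(Q,\ZZ)$ and $[N]\in H_{2d}(N,\ZZ)$ be generators, and let
$X_y$ be a general fibre of $f$. The image $u_X$ of $u$ in $H^{2b}(X,\ZZ)$
comes from $H^{2b}(Z,\ZZ)$, because $\hat X$ comes from $\hat Z$. It is
therefore Poincar\'e dual to $\delta\,[X_y]$ for some integer $\delta$. By
multiplicativity of the Hochschild--Serre spectral sequence,
$$\pm\langle\ell^d,[N]\rangle=\langle\ell^d\cup u_X,[X]\rangle
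=\delta\,(\ell^d\cdot X_y).$$
Let $C$ be an irreducible component of an arbitrary fibre $X_z$. The class
of a lift of $C$ to $\hat X$ is an integer multiple of $[N]$. So the
positive number $\ell^d\cdot C$ is an integer multiple of
$\ell^d\cdot X_y$. In particular
\begin{equation}\label{volume}
\ell^d\cdot C\geq\ell^d\cdot X_y .
\end{equation}

Let $x$ be a general point of $C$, and let $v:(X,x)\to(\CC^d,0)$ restrict
to a coordinate system on $C$. The germ
$$(v,f):(X,x)\lo(\CC^d\times Z,(0,z))$$
is finite, of some degree $m_C\geq1$. The fibres of an equidimensional
proper map onto a normal space, counted with these multiplicities, form a
continuous family of cycles \cite{bar}. Hence
$\ell^d\cdot X_y=\sum_Cm_C\,(\ell^d\cdot C)$, the sum being over the
components of $X_z$. By (\ref{volume}) there is only one component, and
$m_C=1$.

A finite germ of degree one onto a normal germ is an isomorphism. So
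$\CC^d\times Z$ is smooth at $(0,z)$, and $Z$ is smooth at $z$.
\end{proof}

Since $Z$ is smooth and $f$ is generically a submersion, $A$ descends to a
$\CC$VHS on $Z$, with top Hodge bundle $\LL$.

\subsection{The direct images}\label{direct}

\begin{prop}\label{lisse}
The sheaves $R^if_*\QQ$ are locally constant.
\end{prop}

\begin{proof}
Let $P$ be one of the perverse sheaves given by theorem~\ref{saito}(a). We
have to show that it is a shifted local system. Up to a shift of degrees,
$H^\bullet(\hat Z,P)$ is a direct summand of
$H^\bullet(\hat X,\QQ)=H^\bullet(N,\QQ)$, so it is finite dimensional. For
every representation $B$ of $Q$, over $\QQ$ or $\RR$, there is a spectral
sequence
\begin{equation}\label{cartan}
H^i\bigl(Q,H^j(\hat Z,P)\otimes B\bigr)\Longrightarrow
H^{i+j}(Z,P\otimes B).
\end{equation}

We first check that $H^\bullet(\hat Z,P)\neq0$. Let $B$ be the real
polarized variation with $B\otimes\CC=S^kA\oplus\overline{S^kA}$, its
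weight being chosen so negative that $B^{\rm top}=\LL^k$. By
theorem~\ref{saito}(b) and (c), the space $H^0(Z,P\otimes B)\otimes\CC$
contains $H^0(Z,\mathcal S(P)\otimes\LL^k)$. This is non-zero for large
$k$, since $\LL$ is ample. Our claim follows from (\ref{cartan}).

Now let $j$ be the largest integer with $H^j(\hat Z,P)\neq0$, and take for
$B$ the dual of this representation. The cohomology sheaves of $P$ lie in
degrees $\geq-b$, so $j\geq-b$. By Poincar\'e duality for $Q$, the term
$(2b,j)$ of (\ref{cartan}) is the space of coinvariants of $B^*\otimes B$.
It is non-zero, and it survives because it lies in a corner. But a
perverse sheaf on a $b$-dimensional variety has no cohomology in degree
$>b$. Hence $2b+j\leq b$, so that $j=-b$.

It follows that $H^{-b}(Z,P\otimes B)=(B^*\otimes B)^Q\neq0$. This means
that there is a non-zero morphism of perverse sheaves $B^*[b]\to P$. Its
image is a non-zero shifted local system on $Z$. So $P$ is the
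intersection complex of a variation $H$ on a dense open subset of $Z$, and
some non-zero local subsystem of $H$ extends to $Z$.

By Deligne \cite[1.13]{de}, the local system underlying $H$ is semisimple
and its isotypic components are subvariations. As $H$ is irreducible as a
variation, it is isotypic as a rational local system. Therefore all of $H$
extends to $Z$, and $P$ is a shifted local system.
\end{proof}

\subsection{End of the proof of theorem~\ref{subm}}
We use the following consequence of the ampleness of $\Omega^1_X$, which
can be found in \cite{lmw}:
\begin{equation}\label{euler}
\chi(X,\PP)>0\quad\text{for every non-zero perverse sheaf $\PP$ on $X$.}
\end{equation}
Indeed, by Kashiwara's index theorem \cite{kas}, $\chi(X,\PP)$ is the
intersection number of the zero section of $T^*X$ with the characteristic
cycle of $\PP$. This cycle is non-zero, effective and conical. Such an
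intersection number is positive in an ample bundle, by the theorem of
Fulton and Lazarsfeld \cite[theor.~12.1]{fu}.

Suppose that $f$ has a critical point $x$. On a neighbourhood $O$ of
$f(x)$ there is then a holomorphic function $g$ without critical points,
such that $g(f(x))=0$ and $d(g\circ f)_x=0$. Let $\PP$ be the perverse
sheaf of vanishing cycles of $g\circ f$ on $f^{-1}(O)$. Its support
$\Sigma$ is the set of critical points of $g\circ f$ in the zero level.
By A'Campo's theorem \cite{ac}, its stalk at every point of $\Sigma$ is
non-zero. Vanishing cycles commute with proper direct images, so
proposition~\ref{lisse} gives $Rf_*\PP=0$.

The set $f(\Sigma)$ is analytic and non-empty. Replace $O$ by a small
neighbourhood of one of its smooth points, on which there is a holomorphic
retraction $r:O\to f(\Sigma)$. By Sard's theorem, for general
$z\in f(\Sigma)$ the set $Y_z=(r\circ f)^{-1}(z)$ is a submanifold
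transverse to a Whitney stratification adapted to $\PP$. Then
$$\PP'=\PP_{|Y_z}[-\dim f(\Sigma)]$$
is a non-zero perverse sheaf. Its support $\Sigma\cap X_z$ is compact, so
$\PP'$ extends by zero to a perverse sheaf on $X$. Up to a shift,
$R\Gamma(X,\PP')$ is the stalk of $Rf_*\PP$ at $z$, which vanishes. This
contradicts (\ref{euler}).

So $f$ is a submersion. With propositions~\ref{dimension}
and~\ref{smooth}, this proves theorem~\ref{subm}. \qed

\section{First Pontryagin class of the base}\label{first}

Koziarz and Mok \cite{km}, adapting an identity of Feder, exploit the
vanishing of the Chern classes of the relative tangent bundle above its
rank. They do so when the base is known to be a ball quotient. We use the
same vanishing to identify the base.

\begin{prop}\label{pont}
Let $X$ be a compact ball quotient of dimension $n=b+d$, with
$b,d\geq1$. Let $f:X\to Z$ be a holomorphic submersion onto a compact
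complex manifold of dimension $b$. Then $K_Z$ is ample and
$$(b+1)\,p_1(Z)=c_1(Z)^2\quad\text{in }H^4(Z,\RR).$$
\end{prop}

\begin{proof}
Put $\ell=c_1(K_X)/(n+1)$. By Hirzebruch proportionality,
$c(\Omega^1_X)=(1+\ell)^{n+1}$ in real cohomology. Put
$$K=c_1(K_Z),\qquad s=K^2-c_2(Z),\qquad
\kappa_j=f_*(\ell^{d+j})\in H^{2j}(Z,\RR).$$
The number $\kappa_0$ is positive. The class $\kappa_1$ is K\"ahler, since
it is represented by the fibre integral of the $(d+1)$-th power of a
K\"ahler form.

The bundle $\Omega^1_{X/Z}$ has rank $d$, and its total Chern class is
$$(1+\ell)^{n+1}\,f^*(1-K+s-\cdots).$$
Integrating $c_{d+1}(\Omega^1_{X/Z})=0$ along the fibres gives
$\binom{n+1}{d+1}\kappa_1=\binom{n+1}{d}\kappa_0K$, that is
\begin{equation}\label{kappa}
\kappa_1=\frac{d+1}{b+1}\,\kappa_0K .
\end{equation}
So $K_Z$ is ample. This finishes the proof when $b=1$.

Suppose $b\geq2$. We integrate the classes
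$\ell\,c_{d+1}(\Omega^1_{X/Z})$ and $c_{d+2}(\Omega^1_{X/Z})$, both zero,
along the fibres. Dividing by $\binom{n+1}{d+1}$ and $\binom{n+1}{d+2}$
respectively, we get
\begin{align*}
\kappa_2&=\frac{d+1}{b+1}\,K\kappa_1-\frac{d(d+1)}{(b+1)(b+2)}\,\kappa_0s,\\
\kappa_2&=\frac{d+2}{b}\,K\kappa_1-\frac{(d+1)(d+2)}{b(b+1)}\,\kappa_0s .
\end{align*}
The difference of these two equations is
$$\frac{n+2}{b(b+1)}\,K\kappa_1=\frac{2(n+2)(d+1)}{b(b+1)(b+2)}\,\kappa_0s .$$
Together with (\ref{kappa}) this gives $2(b+1)s=(b+2)K^2$. Since
$p_1(Z)=K^2-2c_2(Z)=2s-K^2$, the proposition follows.
\end{proof}

\section{Proof of theorem~\ref{main} and of corollaries~\ref{bundle}
and~\ref{hermitian}}\label{end}

\subsection{Proof of theorem~\ref{main}}
Suppose that $N$ and $Q$ are non-trivial. By section~\ref{normal} we may
assume $(*)$. Theorem~\ref{subm} provides a holomorphic submersion
$f:X\to Z$ with $0<\dim Z=b<n$, and proposition~\ref{pont} applies to it.

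If $b=1$, then $Z$ is a curve of genus at least two. If $b\geq2$, Yau's
theorem \cite{yau} for manifolds with ample canonical bundle states that
$$\bigl(c_1(Z)^2-(b+1)p_1(Z)\bigr)\cdot K_Z^{b-2}
=\bigl(2(b+1)c_2(Z)-b\,c_1(Z)^2\bigr)\cdot K_Z^{b-2}\geq0,$$
with equality only when the K\"ahler--Einstein metric has constant
holomorphic sectional curvature. In both cases $Z$ is a compact quotient
of $\BB^b$.

By \cite[cor.~1]{km} there is no holomorphic submersion from a compact
quotient of $\BB^n$ onto a compact quotient of $\BB^b$ when $1\leq b<n$.
This contradiction proves the theorem. \qed

\subsection{Proof of corollaries~\ref{bundle} and~\ref{hermitian}}
Let $F\to M\to B$ be a locally trivial bundle of closed manifolds of
positive dimension, with $M$ connected and aspherical. Replacing $B$ by a
finite cover, we may assume that $F$ is connected. We recall why $F$ and
$B$ are aspherical.

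The contractible space $\tilde M$ is a bundle over the universal cover
$\tilde B$, whose fibre $F'$ is a connected covering of $F$. Fix a field
of coefficients. Let $i$ and $j$ be the largest degrees in which
$\tilde B$ and $F'$ have non-zero homology. The term $E^2_{i,j}$ of the
Serre spectral sequence is non-zero and survives, so $i=j=0$. Thus
$\tilde B$ is simply connected and acyclic over every field, hence
contractible. The homotopy exact sequence now shows that $F$ is aspherical
and that
$$1\lo\pi_1(F)\lo\pi_1(M)\lo\pi_1(B)\lo1$$
is exact.

Closed topological manifolds have the homotopy type of finite complexes
\cite{ks}, and in positive dimension they are not contractible. So
$\pi_1(F)$ and $\pi_1(B)$ are infinite groups of type $F$. If $\pi_1(M)$
is a cocompact lattice in $PU(n,1)$, this contradicts theorem~\ref{main}.
This proves corollary~\ref{bundle}, and also corollary~\ref{hermitian} when
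$\Omega$ has rank one. In higher rank, every normal subgroup of an
irreducible lattice is finite or of finite index \cite{mar}, which gives
the remaining cases. \qed

\end{document}
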